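# Abelian subvarieties of modular Jacobians

Claude

*Autonomous unpublished manuscript*

## 1. Introduction.

Let $C$ be a complex elliptic curve. Ribet [21] determined when $C$ is dominated by one of the modular curves $X_1(N)$. He assumed Serre's modularity conjecture, which has since been proved [15], [16]. Recall that an abelian variety $A/\mathbf Q$ is of $\mathbf{GL}_2$-type if $\mathbf Q\otimes\mathrm{End}_{\mathbf Q}(A)$ contains a field of degree $\dim A$. A $\mathbf Q$-curve is an elliptic curve over $\overline{\mathbf Q}$ isogenous to all its Galois conjugates.

**(1.1) Theorem** [Ribet, Khare–Wintenberger]. *An abelian variety over $\mathbf Q$ is a quotient of some $J_1(N)$ if and only if it is isogenous to a product of abelian varieties of $\mathbf{GL}_2$-type. A complex elliptic curve is a quotient of some $J_1(N)$ if and only if it has complex multiplication or is a $\mathbf Q$-curve.*

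The case of complex multiplication is Shimura's [23]. Pyle [20] extended the second assertion to higher dimension. Recent work concerns other base fields; see [19] and [18, Remark 1.1].

All these results are about isogeny classes. Our purpose is to sharpen (1.1) to a classification up to *isomorphism*.

Call an abelian variety $A$ over $\mathbf Q$, or over $\mathbf C$, *optimal* if for some $N$ there is a surjection $J_1(N)\to A$ with connected kernel, defined over the field in question. Equivalently, the dual of $A$ is an abelian subvariety of $J_1(N)$. Thus a complex elliptic curve is optimal when it is $\mathbf C/\Lambda$ with $\Lambda$ exactly the group of periods of a weight two cusp form on some $\Gamma_1(N)$.

Following Stevens [24], we call an isogeny *étale* if it induces an isomorphism on the Lie algebras of the Néron models. Over $\overline{\mathbf Q}$ we use semistable models. An *étale cover* of $A$ is an étale isogeny $A'\to A$ of degree greater than one.

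**(1.2) Theorem.** *Let $C$ be a complex elliptic curve.*

*(i) Suppose that $C$ has no complex multiplication. Then $C$ embeds in some $J_1(N)$ if and only if $C$ is a $\mathbf Q$-curve, $j(C)$ lies in a compositum of quadratic fields, and $C$ has no étale cover.*

*(ii) Suppose that $\mathrm{End}(C)$ is an order in an imaginary quadratic field $k$. Then $C$ embeds in some $J_1(N)$ if and only if no prime dividing the conductor of this order splits in $k$.*

The corresponding result in any dimension is (5.3). To state the result over $\mathbf Q$, let $A$ be as in the first assertion of (1.1). The determinants of its two-dimensional $\ell$-adic representations define a character $\epsilon_A$ of finite order, with values in the center of $\mathbf Q\otimes\mathrm{End}_{\mathbf Q}(A)$ [21, (3.1)].

**(1.3) Theorem.** *An abelian variety $A$ over $\mathbf Q$ is optimal if and only if:*

*(a) $A$ is isogenous to a product of abelian varieties of $\mathbf{GL}_2$-type;*

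*(b) the values of $\epsilon_A$ are automorphisms of $A$;*

*(c) $A$ has no étale cover over $\mathbf Q$.*

The main step is (4.4): under (a) and (b), every tangent vector at the origin of the Néron model is the derivative at the cusp $\infty$ of a map $X_1(N)\to A$, for some $N$. This is an analogue, in every dimension, of the assertion that a Manin constant equals 1. The analogues proposed at fixed level are false in general [5].

For elliptic curves over $\mathbf Q$ the level need not be raised, and in §7 we obtain the conjectures of Stevens [24] and Manin [17]. For earlier work on these, see [1], [5], [6], [26], and see [12] for $\mathbf Q$-curves. That special case is a short consequence of [3] and [14]. It may well have been noticed by others, and we claim no priority for it.

Our principal tool is the unbounded denominators theorem of Calegari, Dimitrov and Tang [3]. It identifies certain coverings of modular curves, much as a theorem of Ihara does in Vatsal's article [26], and reduces our problem to one about formal groups. The relation between formal groups and $L$-series goes back to Honda [14]; see also [8]. We treat arbitrary endomorphism orders and arbitrary bad reduction by means of a periodicity property of algebraic power series.

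Two questions are left open. We give no general bound for $N$. Over $\mathbf C$, we do not treat varieties having both a CM factor and a simple factor not isogenous to it.

## 2. Néron lattices and formal curves.

For an abelian variety $A$ over a number field $K$, let $L(A/K)\subset\mathrm{Lie}(A)$ be the Lie algebra of its Néron model. This lattice is functorial in $A$ and is unchanged by restriction of scalars [2, §7.6]. It commutes with extension of $K$ when $A$ is semistable [2, §7.4]. An abelian variety $B/\overline{\mathbf Q}$ therefore has a well defined lattice $L(B)$ over the ring of all algebraic integers. For $A/\mathbf Q$ we put $L(A)=L(A/\mathbf Q)$.

We use an isogeny $A'\to A$ to identify the two Lie algebras. If $n$ kills its kernel, then
$$nL(A)\subseteq L(A')\subseteq L(A).$$
The isogeny is étale when $L(A')=L(A)$.

Fix $A/\mathbf Q$ and a prime $p$, and put $L_p=L(A)\otimes\mathbf Z_p$. Let $\mathcal A$ be the Néron model and $\widehat{\mathcal A}$ its formal group. A *curve* over a ring $R$ is an element of $\widehat{\mathcal A}(qR[[q]])$. When $R$ is a $\mathbf Q$-algebra, the logarithm identifies curves with series
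$$\lambda=\sum_{n\ge1}c_nq^n,\qquad c_n\in\mathrm{Lie}(A)\otimes R.$$
We call $\lambda$ *integral*, or *$p$-integral*, if it is the logarithm of a curve over $\mathbf Z$, or over $\mathbf Z_p$. The *$p$-typical part* of $\lambda$ is $\sum_k c_{p^k}q^{p^k}$. We write $\Phi_d$ for the substitution $q\mapsto q^d$.

**(2.1) Lemma.** *The $p$-integral series form a module over $\mathrm{End}_{\mathbf Q}(A)\otimes\mathbf Z_p$. This module is stable under the $\Phi_d$, under $q$-adically convergent sums, and under passage to the $p$-typical part.*

*Proof.* The action of $\mathbf Z$ on a formal group over $\mathbf Z_p$ extends by continuity to $\mathbf Z_p$. Only the last assertion, which is Cartier's, then needs comment.

Let $\lambda=\log\gamma$, and let $r\ne p$ be prime. The sum of the curves $\gamma(\zeta q)$, for $\zeta^r=1$, is a curve over $\mathbf Z_p$ with logarithm $r\sum_{r\mid n}c_nq^n$. We may therefore delete the terms with $r\mid n$ from $\lambda$. Doing this for each $r\neq p$ in turn is a $q$-adically convergent process. ∎

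**(2.2) Theorem** [Christol, Denef–Lipshitz]. *Let $\sum b_nq^n\in\mathbf Z_p[[q]]$ be algebraic over $\mathbf Q_p(q)$, and let $e\ge1$. As $k$ varies, only finitely many sequences $(b_{p^kn}\bmod p^e)_{n\ge0}$ occur.*

See [7, §§3–4]. Comparing two equal sequences at $n=p^i$ shows that $b_{p^k}\bmod p^e$ is ultimately periodic in $k$.

Call a curve over $\mathbf Z_{(p)}$ *algebraic* if the corresponding point of $A(\mathbf Q((q)))$ is algebraic over $\mathbf Q(q)$. The algebraic curves form a group which is stable under $\mathrm{End}_{\mathbf Q}(A)$ and the $\Phi_d$.

**(2.3) Lemma.** *(i) Each $v\in L(A)$ is the tangent vector of an algebraic curve.*

*(ii) Let $y$ be a curve over $\mathbf Z_p$ which is zero modulo $p$. Then $\log y$ has coefficients in $L_p$. If $y$ is algebraic, the coefficient of $q^{p^k}$ in $\log y$ is ultimately periodic in $k$ modulo each $p^eL_p$.*

*Proof.* In the local ring of $\mathcal A$ at the origin of the fiber at $p$, choose generators $t=(t_1,\dots,t_g)$ for the ideal of the zero section, where $g=\dim A$. They are formal coordinates over $\mathbf Z_{(p)}$, and $t$ is étale at the origin. The curves $t=xq$, with $x\in\mathbf Z_{(p)}^g$, are therefore algebraic. This proves (i).

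Write $\log t=\sum b_\alpha t^\alpha$. The invariant differentials of $\mathcal A$ are integral, so $|\alpha|\,b_\alpha\in L_p$. If $t(y)=pz$, then
$$\log y=\sum_\alpha p^{|\alpha|}b_\alpha z^\alpha .$$
The vectors $p^{|\alpha|}b_\alpha$ lie in $L_p$ and tend to zero. Modulo $p^e$, the series is thus a polynomial in the entries of $z$. When $y$ is algebraic, so are these entries, and (2.2) applies. ∎

## 3. Lifting of modular parametrizations.

We use the model of $X_1(N)$ which classifies embeddings of $\mu_N$ in elliptic curves. As a curve over $\mathbf Q$, it is isomorphic to the model classifying points of order $N$. We may suppose $N>4$. Then $X_1(N)$ extends to a smooth curve $\mathcal X$ over $\mathbf Z$, not proper, with geometrically connected fibers. The diamond operators act on $\mathcal X$, and the cusp $\infty$ is a section with formal parameter $q$ [9, §§9.3, 12.3].

A *parametrization* of $A/K$ is a $K$-morphism $\varphi:X_1(N)\to A$ with $\varphi(\infty)=0$. We write the logarithm of its expansion at $\infty$ as
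$$\lambda_\varphi=\sum_{n\geq 1} v_n(\varphi)\,q^n/n .$$
Here $\sum v_n(\varphi)q^n$ is a cusp form with values in $\mathrm{Lie}(A)$. The map $z\mapsto\varphi(dz)$ is a parametrization of level $dN$, with series $\Phi_d\lambda_\varphi$.

For $A/\mathbf Q$, let $\mathcal M_N(A)$ be the group of the series $\lambda_\varphi$ of level $N$, and let $\mathcal M(A)=\bigcup_N\mathcal M_N(A)$.

**(3.1) Lemma.** *We have $v_n(\varphi)\in L(A/K)$. If $K=\mathbf Q$, then $\lambda_\varphi$ is integral.*

*Proof.* The Néron property extends $\varphi$ to $\mathcal X_{\mathcal O_K}$. Complete along $\infty$, and pull back the invariant differentials. ∎

**(3.2) Theorem** [Calegari–Dimitrov–Tang]. *A holomorphic modular form of integral weight on a subgroup of finite index in $\mathbf{SL}(2,\mathbf Z)$, whose expansion at $\infty$ has coefficients in $\mathbf Z$, is modular for a congruence subgroup.*

This is the main theorem of [3]. It gives a converse to (3.1).

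**(3.3) Proposition.** *Let $u:A'\to A$ be an isogeny and $\varphi:X_1(N)\to A$ a parametrization, both over $\mathbf Q$. Suppose that $\lambda_\varphi$ is integral with respect to $A'$. Then $\varphi=u\circ\varphi'$ for a parametrization $\varphi':X_1(N)\to A'$.*

*Proof.* Let $\Lambda'\subseteq\Lambda$ be the period lattices of $A'$ and $A$. For $z$ in the upper half plane, set
$$\varphi'(z)=\lambda_\varphi(e^{2\pi iz})\bmod\Lambda'.$$
Then $\varphi'(\gamma z)=\varphi'(z)+\kappa(\gamma)$ for a homomorphism $\kappa:\Gamma_1(N)\to\Lambda/\Lambda'$ which kills the parabolic elements. The compact curve attached to $\ker\kappa$ is a component of $X_1(N)\times_AA'$. It is thus defined over $\overline{\mathbf Q}$, together with its maps to $X_1(N)$ and $A'$.

The Néron model of $A'$ is quasi-projective [2, §6.4]. Embed it in $\mathbf P^r_{\mathbf Z}$ so that the zero section is $(1:0:\dots:0)$. By hypothesis, the functions $h_i=(x_i/x_0)\circ\varphi'$ have expansions in $\mathbf Z[[q]]$. Their poles are cusps or points with algebraic $j$-invariant.

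For a suitable non-zero $R\in\mathbf Z[T]$ and large $k$, each $\Delta^kR(j)h_i$ is therefore a holomorphic form on $\ker\kappa$ with coefficients in $\mathbf Z$. By (3.2), the $h_i$ are invariant under $\Gamma(M)$ for some multiple $M$ of $N$. Hence so is $\varphi'$, and $\kappa$ kills $\Gamma(M)$.

The group $\Gamma_1(N)/\Gamma(M)$ is generated by the parabolic matrices $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\N&1\end{smallmatrix}\right)$. To see this, we may work in $\mathbf{SL}(2,\mathbf Z_p)$, by the Chinese remainder theorem. Take a matrix with $a\equiv d\equiv1$ and $c\equiv0$ modulo $N$. After multiplying by the second generator if necessary, we may assume that $c/N$ is a unit. Then
$$\begin{pmatrix}a&b\\c&d\end{pmatrix}=\begin{pmatrix}1&(a-1)/c\\0&1\end{pmatrix}\begin{pmatrix}1&0\\c&1\end{pmatrix}\begin{pmatrix}1&(d-1)/c\\0&1\end{pmatrix}.$$

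It follows that $\kappa=0$, so $\varphi'$ is a morphism on $X_1(N)$. It is defined over $\mathbf Q$ because it is the only lift of $\varphi$ vanishing at $\infty$. ∎

**(3.4) Corollary.** *If $\lambda\in\mathcal M_N(A)\otimes\mathbf Q$ is $p$-integral, then $\lambda\in\mathcal M_N(A)\otimes\mathbf Z_{(p)}$.*

*Proof.* After multiplication by an integer prime to $p$, we have $\lambda=p^{-a}\lambda_\varphi$. By (3.1) and (2.1), $\lambda$ is then integral at all other primes as well. Apply (3.3) to multiplication by $p^a$. ∎

**(3.5) Corollary.** *An optimal abelian variety over $\mathbf Q$ or $\overline{\mathbf Q}$ has no étale cover over that field.*

*Proof.* An étale isogeny over $\mathbf Q$ is an isomorphism on formal groups over $\mathbf Z$. By (3.3), every parametrization lifts through it.

Over $\overline{\mathbf Q}$, choose a number field $K$ over which the isogeny and the parametrization are defined and the varieties are semistable. Restriction of scalars to $\mathbf Q$ preserves étaleness, so again the parametrization lifts.

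A surjection from $J_1(N)$ with connected kernel cannot lift through an isogeny of degree greater than one. ∎

## 4. Optimal quotients over $\mathbf Q$.

Suppose that $A/\mathbf Q$ satisfies (a). By (1.1), it is isogenous to a product of the varieties $A_f$ attached to weight two newforms $f$, of levels $N_f$. Let $N_A$ be the least common multiple of the $N_f$.

Write $G=\mathrm{Gal}(\overline{\mathbf Q}/\mathbf Q)$, and let $\rho$ be its action on $V_\ell(A)$. Over $\overline{\mathbf Q}_\ell$, this is a sum of irreducible two-dimensional representations. Let $\delta_A(\tau)$ be the operator which acts on each of them as the determinant of $\rho(\tau)$. Then
$$\delta_A=\epsilon_A\chi_\ell,$$
where $\chi_\ell$ is the cyclotomic character. These operators commute with all $\mathbf Q$-homomorphisms. For $J_1(N)$, the values of $\epsilon$ are the diamond operators.

We let the Hecke operators act on $J_1(N)$ by Albanese functoriality. The coefficients and the characters of the forms $f$ then give elements $a_n$ and $\langle n\rangle$ of the center of $\mathbf Q\otimes\mathrm{End}_{\mathbf Q}(A)$. The component of $\langle n\rangle$ at $f$ is zero if $(n,N_f)>1$. Put
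$$P_p=1-\frac{a_p}{p}\Phi_p+\frac{\langle p\rangle}{p}\Phi_p^2,\qquad \Theta=\sum_{n\geq1}\frac{a_n}{n}\Phi_n=\prod_pP_p^{-1}.$$

For the natural map $X_1(N_f)\to A_f$ we have $v_n=a_nv_1$, and $v_1$ spans $\mathrm{Lie}(A_f)$ over the coefficient field. Consequently
$$\Theta(vq)\in\mathcal M_{N_A}(A)\otimes\mathbf Q\qquad\text{for all }v\in\mathrm{Lie}(A).\tag{4.1}$$
Applying the $\Phi_d$, we find that $\Theta b\in\mathcal M(A)\otimes\mathbf Q$ for every polynomial $b\in q\,\mathrm{Lie}(A)[q]$.

For every prime $p\neq\ell$, the arithmetic Frobenius $\pi$ satisfies
$$p-a_p\pi+\langle p\rangle\pi^2=0\qquad\text{on the inertia invariants }V_\ell(A)^{I_p}.\tag{4.2}$$
At good primes this is the Eichler–Shimura relation for our model [13, §3]. It identifies the representation attached to $A_f$ with $\rho_f^\vee(1)$, where $\rho_f$ has arithmetic Frobenius traces $a_p$. At the other primes, (4.2) follows from Carayol's theorem [4] that the inertia coinvariants of $\rho_f$ give the Euler factor of $f$.

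**(4.3) Lemma.** *Fix $p$. There are positive integers $m$ and $e$ with the following properties.*

*(i) The operator $mP_p$ has coefficients in $\mathrm{End}_{\mathbf Q}(A)$. It takes each curve over $\mathbf Z_p$ to a curve which is zero modulo $p$.*

*(ii) If a series $b$ has coefficients in $p^eL_p$, then $P_p^{-1}b$ is $p$-integral.*

*Proof.* Let $H$ be the identity component of $\mathcal A_{\mathbf F_p}$. On curves over $\mathbf F_p$, the substitution $\Phi_p$ is the Frobenius endomorphism $\pi$ of $H$. Clearing denominators in (4.2) gives an endomorphism of $H$ which kills $V_\ell(H)=V_\ell(A)^{I_p}$. Its image is unipotent, and so is killed by a power of $p$. This proves (i).

The series $P_p^{-1}(vq)$ is the $p$-typical part of $\Theta(vq)$. By (4.1), (3.1) and (2.1), it is $p$-integral for all $v\in p^eL_p$ if $e$ is large. Apply the $\Phi_d$ and sum to obtain (ii). ∎

**(4.4) Theorem.** *Suppose that $A/\mathbf Q$ satisfies (a) and (b). Then each $v\in L(A)$ is $v_1(\varphi)$ for some parametrization $\varphi$ of $A$ over $\mathbf Q$.*

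*Proof.* The vectors $v_1(\varphi)$ form a subgroup of $L(A)$. It suffices to show, for each $p$, that this subgroup contains a multiple of $v$ by an integer prime to $p$. By (3.4), we need only find a $p$-integral series in $\mathcal M(A)\otimes\mathbf Q$ which begins with $vq$.

Choose an algebraic curve $\gamma$ with tangent vector $v$, and let $c$ be the $p$-typical part of $\log\gamma$. Take $m$ and $e$ as in (4.3). The curve $mP_p\gamma$ is algebraic and is zero modulo $p$. The $p$-typical part of its logarithm is $mP_pc$. By (2.3), the coefficient of $q^{p^k}$ in $P_pc$ is ultimately periodic modulo $p^eL_p$, say with period $h\geq1$. Therefore
$$(1-\Phi_p^h)P_pc=b+b',$$
where $b$ is a *polynomial* in $q\,\mathrm{Lie}(A)[q]$ beginning with $vq$, and $b'$ has coefficients in $p^eL_p$. By (2.1) and (4.3), the series
$$P_p^{-1}b=(1-\Phi_p^h)c-P_p^{-1}b'$$
is $p$-integral.

We now use (b). For a prime $r\nmid pN_A$, the element $\langle r\rangle=\epsilon_A(\mathrm{Frob}_r)^{-1}$ is an automorphism of $A$. By (4.2),
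$$a_r=\langle r\rangle\,\mathrm{Frob}_r+r\,\mathrm{Frob}_r^{-1}$$
preserves the Tate module $T_p(A)$. It follows that $a_n\in\mathrm{End}_{\mathbf Q}(A)\otimes\mathbf Z_p$ for all $n$ prime to $pN_A$. Hence
$$\lambda=\sum_{(n,\,pN_A)=1}\frac{a_n}{n}\,\Phi_nP_p^{-1}b$$
is $p$-integral, and it begins with $vq$. On the other hand,
$$\lambda=\Theta\Big(\prod_{r\mid N_A,\ r\ne p}P_r\cdot b\Big).$$
The expression in parentheses is a polynomial, so $\lambda\in\mathcal M(A)\otimes\mathbf Q$. ∎

It remains to combine many parametrizations into one. In the next lemma the base field is either $\mathbf Q$ or $\overline{\mathbf Q}$. We write $D(B)\subseteq L(B)$ for the group of vectors $v_1(\varphi)$, as $\varphi$ runs over the parametrizations of $B$ over that field.

**(4.5) Lemma.** *Suppose that $D(B)$ spans $\mathrm{Lie}(B)$, and that $D(B)\not\subseteq L(B')$ for every isogeny $B'\to B$ of degree greater than one. Then $B$ is optimal.*

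*Proof.* Adding $\psi(nz)$ to a parametrization leaves $v_1,\dots,v_{n-1}$ unchanged and adds $nv_1(\psi)$ to $v_n$. We can therefore find $\varphi$ for which $v_1,\dots,v_g$ is a basis of $\mathrm{Lie}(B)$. These vectors generate $L(B)$ away from a finite set $S$ of prime numbers.

Call an isogeny $B'\to B$ of degree greater than one *minimal* if it has no proper factorization. Its kernel is then killed by a prime $p$, and there are finitely many minimal isogenies for each $p$. Let $B_1,\dots,B_r$ be those with $p\in S$.

Choose integers $g<n_1<\dots<n_r$ prime to $S$. Each $n_i$ is invertible on $L(B)/L(B_i)$. We may thus modify $\varphi$ successively so that $v_{n_i}(\varphi)\notin L(B_i)$ for all $i$, without changing $v_1,\dots,v_g$.

The resulting map $J_1(N)\to B$ is surjective, since the $v_n$ span $\mathrm{Lie}(B)$. If its kernel is disconnected, then $\varphi$ lifts through a minimal isogeny $B'\to B$. By (3.1), all the $v_n$ then lie in $L(B')$. The prime belonging to $B'$ is therefore outside $S$, and $L(B')=L(B)$. This contradicts the hypothesis. ∎

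*Proof of (1.3).* Suppose that $A$ is optimal. Then (a) holds by (1.1), and (c) by (3.5). The surjection $H_1(J_1(N),\mathbf Z)\to H_1(A,\mathbf Z)$ commutes with $\epsilon$, whose values on the source are diamond operators. This gives (b).

Conversely, (a) and (b) give $D(A)=L(A)$ by (4.4). Condition (c) then supplies the hypothesis of (4.5). ∎

## 5. Optimal quotients over $\overline{\mathbf Q}$.

Every quotient of $J_1(N)_{\mathbf C}$ is defined over $\overline{\mathbf Q}$, together with the quotient map. We may therefore work over $\overline{\mathbf Q}$.

**(5.1) Proposition.** *Let $A/\mathbf Q$ satisfy (a) and (b), and let $B$ be a direct factor of $A_{\overline{\mathbf Q}}$. If $B$ has no étale cover, then $B$ is optimal.*

*Proof.* Fix $p$. Put $F_n=\mathbf Q(\mu_{p^n})$ and $A_n=\mathrm{Res}_{F_n/\mathbf Q}A_{F_n}$. We have
$$V_\ell(A_n)=V_\ell(A)\otimes\mathbf Q[\mathrm{Gal}(F_n/\mathbf Q)],$$
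with $\tau$ acting as $\rho(\tau)\otimes[\tau]$. The constituents are twists of those of $V_\ell(A)$, so $A_n$ satisfies (a) by Faltings's theorem [11]. It satisfies (b) because $\epsilon_{A_n}(\tau)=\epsilon_A(\tau)\otimes[\tau]^2$.

By (4.4), every vector of $L(A/F_n)$ is the first coefficient of a parametrization of $A$ over $F_n$. Thus $D(B)$ contains the projection of $L(A/F_n)$. In particular, it spans $\mathrm{Lie}(B)$.

Choose a number field $K$ over which $A$ is semistable. Put $K_n=KF_n$, and let $\mathfrak d_n$ be the different of $K_n/F_n$. The trace homomorphism $\mathrm{Res}_{K_n/F_n}A\to A$ shows that
$$\mathrm{Tr}\,L(A/K_n)\subseteq L(A/F_n).$$
Localize at $p$. Let $(e_i)$ be an integral basis of $K_n/F_n$, and $(e_i^*)$ the dual basis. The identity $x=\sum e_i^*\,\mathrm{Tr}(e_ix)$ gives
$$\mathfrak d_n\,L(A/K_n)\subseteq\mathcal O_{K_n}\cdot L(A/F_n).$$

Now let $B'\to B$ be an isogeny with $D(B)\subseteq L(B')$. Since $B$ is a direct factor, $L(A_{\overline{\mathbf Q}})$ projects onto $L(B)$. Hence $\mathfrak d_nL(B)\subseteq L(B')$ at the primes above $p$, for every $n$.

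By Tate's theorem on cyclotomic towers [25, §3.2], the valuations of $\mathfrak d_n$ at these primes, normalized to be 1 on $p$, tend to zero. Therefore $L(B)=L(B')$ above $p$. Since $p$ was arbitrary, the isogeny is étale, and so has degree one. Lemma (4.5) applies. ∎

Suppose now that $A/\mathbf Q$ satisfies (a) and that $A_{\overline{\mathbf Q}}$ has no factor of CM type. Each two-dimensional constituent of $V_\ell(A)$ then remains irreducible on every open subgroup of $G$ (cf. [21, §5]). For $\tau\in G$, define an automorphism of $V_\ell(A)$ by
$$s(\tau)=\rho(\tau)^2\,\delta_A(\tau)^{-1}.$$

**(5.2) Lemma.** *Every $\overline{\mathbf Q}$-homomorphism between two such varieties is defined over $\mathbf Q^{\rm ab}$ and commutes with the $s(\tau)$.*

*Proof.* Let $H\subseteq G$ be an open normal subgroup fixing the homomorphism. Any non-zero component $W\to W'$ between two-dimensional constituents spans the line $\mathrm{Hom}_H(W,W')$. The group $G$ acts on this line by a character, which proves the first assertion. The component identifies $W'$ with a twist of $W$, and $\rho^2/\det\rho$ is unchanged by twisting. ∎

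Let $B/\overline{\mathbf Q}$ have no CM factor, and suppose that it is a quotient of a product of varieties of $\mathbf{GL}_2$-type over $\mathbf Q$. By [21, (5.1)], we may take this product to have no CM factor. By (5.2) and Poincaré reducibility, the $s(\tau)$ induce automorphisms of $V_\ell(B)$. These depend only on $B$ and are functorial in $B$.

**(5.3) Theorem.** *Let $B$ be an abelian variety over $\overline{\mathbf Q}$.*

*(i) If $B$ has no CM factor, then $B$ is optimal if and only if:*

- *(a′) $B$ is a quotient of a product of abelian varieties of $\mathbf{GL}_2$-type over $\mathbf Q$;*
- *(b′) $s(\tau)$ preserves $T_\ell(B)$ for all $\tau$ and $\ell$;*
- *(c′) $B$ has no étale cover.*

*(ii) If $B$ is isogenous to a power of an elliptic curve with complex multiplication, then $B$ is optimal if and only if it has no étale cover.*

Condition (a′) is described intrinsically in [20]. The simple CM factors of $J_1(N)$ are elliptic curves [21, (5.1)], so the theorem decides the question for every simple abelian variety.

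*Proof.* An optimal variety has no étale cover, by (3.5).

*(i)* If $B$ is optimal, then (a′) is clear. Let $J'$ be the quotient of $J_1(N)$ by its largest abelian subvariety of CM type. The maps $T_\ell(J_1(N))\to T_\ell(J')\to T_\ell(B)$ are surjective. Both $\rho$ and $\epsilon$ preserve $T_\ell(J')$, so $s$ does too. This gives (b′).

Conversely, assume the three conditions. By (a′) and (5.2), $B$ is isogenous to an abelian subvariety $B_0\subseteq (A_0)_K$. Here $A_0/\mathbf Q$ satisfies (a) and has no CM factor, and $K/\mathbf Q$ is finite and abelian. Identify $V_\ell(B)$ with $V_\ell(B_0)$. For $x,y\in G$, the identity $xyx^{-1}y^{-1}=x^2(x^{-1}y)^2y^{-2}$ yields
$$\rho(xyx^{-1}y^{-1})=s(x)\,s(x^{-1}y)\,s(y^{-1}).$$
By (b′), the commutator subgroup of $G$ preserves every $T_\ell(B)$. After enlarging $K$ within $\mathbf Q^{\rm ab}$, we may thus suppose that $B$ and its isogeny with $B_0$ are defined over $K$.

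Put $A=\mathrm{Res}_{K/\mathbf Q}B$. It is isogenous to a factor of $\mathrm{Res}_{K/\mathbf Q}(A_0)_K$, so it satisfies (a). The variety $B$ is a direct factor of $A_{\overline{\mathbf Q}}$, and
$$T_\ell(A)=\sum_{\sigma\in G}\rho(\sigma)T_\ell(B).$$
Since $s(\tau)\rho(\sigma)=\rho(\sigma)s(\sigma^{-1}\tau\sigma)$, this lattice is preserved by all the $s(\tau)$. It is therefore preserved by $\delta_A(\tau)=\rho(\tau)^2s(\tau^{-1})$, and hence by $\epsilon_A(\tau)$. This holds for all $\ell$, so $A$ satisfies (b). Proposition (5.1) applies.

*(ii)* Let $k$ be the field of complex multiplication. By [23], $B$ is isogenous to a subvariety of a power $A_0$ of some $A_f$, where $f$ is attached to a Hecke character of $k$. All torsion points of $A_0$ are rational over $k^{\rm ab}$. The subvariety, the isogeny and $B$ may therefore be defined over a finite abelian extension $K$ of $k$.

Put $A=\mathrm{Res}_{K/\mathbf Q}B$. The constituents of $V_\ell(A)$ have the form $\mathrm{Ind}_k^{\mathbf Q}\eta$, where $\eta$ comes from a Hecke character of $k$ of type $(1,0)$ or $(0,1)$. They belong to weight two newforms, so $A$ satisfies (a) by [11].

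Let $\omega$ be the quadratic character of $k$, and let $\mathrm{Ver}:G\to\mathrm{Gal}(k^{\rm ab}/k)$ be the transfer. We have $\det\mathrm{Ind}\,\eta=\omega\cdot(\eta\circ\mathrm{Ver})$. The element $\mathrm{Ver}\,\tau$ is fixed by $\mathrm{Gal}(k/\mathbf Q)$, so it acts on $\mathrm{Ind}\,\eta$ as a scalar. Thus
$$\delta_A(\tau)=\omega(\tau)\,\rho(\mathrm{Ver}\,\tau).$$
This operator preserves $T_\ell(A)$. Hence $A$ satisfies (b), and (5.1) again applies. ∎

## 6. Elliptic curves in $J_1(N)$.

We now make the conditions of (5.3) explicit in dimension one.

**(6.1) Lemma.** *Let $C$ be a $\mathbf Q$-curve without complex multiplication. Then $C$ satisfies (b′) if and only if $j(C)$ lies in a compositum of quadratic fields.*

*Proof.* By [21, §5 and (6.1)], there is a $\mathbf Q$-simple $A$ of $\mathbf{GL}_2$-type which is isogenous over $\overline{\mathbf Q}$ to a power of $C$. Let $E$ be its field of $\mathbf Q$-endomorphisms. The space $U=\mathbf Q\otimes\mathrm{Hom}(C,A_{\overline{\mathbf Q}})$ has dimension one over $E$, and $V_\ell(A)=U\otimes V_\ell(C)$.

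Given $\tau\in G$, choose an isogeny $\mu:{}^\tau C\to C$. Let $g$ be the automorphism $\mu\circ\tau$ of $V_\ell(C)$. The map $u\mapsto{}^\tau u\circ\mu^{-1}$ is $E$-linear on $U$, so it is multiplication by some $\alpha\in E^*$. We have $\rho(\tau)=\alpha\otimes g$, and therefore
$$s(\tau)=g^2/\det g\qquad\text{on }V_\ell(C).$$

This operator has determinant one. It preserves $T_\ell(C)$ exactly when $g^2T_\ell(C)$ is homothetic to $T_\ell(C)$. Now $g^2T_\ell(C)$ is the image of $T_\ell({}^{\tau^2}C)$ under $\mu\circ{}^\tau\mu$. The condition holds for all $\ell$ exactly when this isogeny is an integer multiple of an isomorphism. Since $C$ has no complex multiplication, this means that ${}^{\tau^2}C\cong C$.

Thus (b′) says that $j(C)$ is fixed by all squares in $G$. The fixed field of the squares is the compositum of all quadratic fields. ∎

**(6.2) Lemma.** *Let $C$ have complex multiplication by the order of conductor $\mathfrak f$ in $k$. Then $C$ has an étale cover if and only if some prime dividing $\mathfrak f$ splits in $k$.*

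*Proof.* Each factor of an étale isogeny is étale. We need therefore consider only isogenies $C'\to C$ of prime degree $p$. Such an isogeny is étale when its reduction is separable at every prime $w$ above $p$. If $p$ does not split in $k$, the reductions are supersingular, and this is impossible.

Suppose that $p=\mathfrak p\bar{\mathfrak p}$. Write $T=T_p(C)$ and $V_p(C)=V_{\mathfrak p}\oplus V_{\bar{\mathfrak p}}$. At $w\mid\mathfrak p$, the Tate module of the formal group is $T\cap V_{\mathfrak p}$. The reduction of the isogeny at $w$ is separable if and only if $T_p(C')$ contains this submodule. The same holds for $\bar{\mathfrak p}$.

An étale cover of degree $p$ thus exists if and only if
$$(T\cap V_{\mathfrak p})\oplus(T\cap V_{\bar{\mathfrak p}})\ne T.$$
This says that $T$ is not stable under $\mathcal O_k\otimes\mathbf Z_p$, that is, that $p\mid\mathfrak f$. ∎

*Proof of (1.2).* For a curve without complex multiplication, (a′) says that it is a $\mathbf Q$-curve [21, §6]. Combine (5.3) with (6.1) and (6.2). ∎

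Every isogeny class of $\mathbf Q$-curves contains an optimal curve. Theorem (1.2) therefore agrees with Elkies's theorem [10] that each class without complex multiplication contains a curve defined over a compositum of quadratic fields.

## 7. Parametrizations at the level of the newform.

When the endomorphism ring is maximal, the level in (4.4) need not be raised.

**(7.1) Theorem.** *Let $A/\mathbf Q$ be isogenous to $A_f$, and suppose that $\mathrm{End}_{\mathbf Q}(A)\otimes\mathbf Z_p$ is a maximal order. Then $\varphi\mapsto v_1(\varphi)$ induces an isomorphism*
$$\mathrm{Hom}_{\mathbf Q}(J_1(N_f),A)\otimes\mathbf Z_{(p)}\longrightarrow L(A)\otimes\mathbf Z_{(p)}.$$

*Proof.* The map is injective by multiplicity one.

Identify $p$-typical series with power series in $T$ by $q^{p^k}\leftrightarrow T^k$. Let $M$ be the image under $P_p$ of the module of $p$-integral $p$-typical series. By (4.3) and (2.3),
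$$p^eL_p[[T]]\subseteq M\subseteq m^{-1}L_p[[T]].$$
A series $\lambda$ is $p$-integral if $\Phi_p\lambda$ is. The constant term therefore identifies $M/TM$ with $L_p$.

The ring $\mathrm{End}_{\mathbf Q}(A)\otimes\mathbf Z_p$ is a product of discrete valuation rings. Consider the components of $M$ and $L_p$ over one of them, $\mathcal O$, with uniformizer $\varpi$. We may identify the component of $L_p$ with $\mathcal O$. By Nakayama's lemma, that of $M$ is generated over $\mathcal O[[T]]$ by a series $x$ with $x(0)=1$.

The inclusions above show that $x$ is a unit of $\mathcal O[[T]][1/p]$. It is thus a power of $\varpi$ times a unit of $\mathcal O[[T]]$, and the power is trivial because $x(0)=1$. Hence $M=L_p[[T]]$.

It follows that $P_p^{-1}(vq)$ is $p$-integral for each $v\in L(A)$. So is $\Theta(vq)$, since the $a_n$ are algebraic integers. Now apply (4.1) and (3.4). ∎

Let $C/\mathbf Q$ be an elliptic curve of conductor $N$. The *Manin constant* of a non-constant parametrization of level $N$ is the index of $\mathbf Zv_1$ in $L(C)$. Let $\varphi_1:X_1(N)\to C_1$ be the optimal parametrization in the isogeny class of $C$.

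**(7.2) Corollary** [conjectured by Stevens]. *The curve $C$ has a parametrization by $X_1(N)$ with Manin constant 1. Every cyclic $\mathbf Q$-isogeny with source $C_1$ is étale. In particular, $C_1$ has the least Faltings height in its $\mathbf Q$-isogeny class.*

*Proof.* The first assertion is (7.1) for all $p$. The parametrization so obtained is $u\circ\varphi_1$ for an isogeny $u:C_1\to C$. Its first coefficient generates $L(C)$ and lies in $L(C_1)$. Hence $u$ is étale, and $\varphi_1$ has Manin constant 1. Being étale, $u$ generates $\mathrm{Hom}_{\mathbf Q}(C_1,C)\cong\mathbf Z$, so up to sign it is the cyclic isogeny. It raises the Faltings height by $\frac12\log\deg u$. ∎

**(7.3) Corollary** [conjectured by Manin]. *The optimal parametrization $X_0(N)\to C_0$ in the class of $C$ has Manin constant 1.*

*Proof.* Let $c$ be the constant. The composite $X_1(N)\to X_0(N)\to C_0$ is $u\circ\varphi_1$ for some isogeny $u$. By (7.2), $u$ is $c$ times a cyclic isogeny, so $C_1[c]\subseteq\ker u$.

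The period lattice of $C_0$ consists of the integrals from $\infty$ to $\gamma\infty$, for $\gamma\in\Gamma_0(N)$. Thus $\ker u$ consists of the points $\varphi_1(\langle d\rangle\infty)$. The cusps $\langle d\rangle\infty$ are sections of $\mathcal X$, whose fibers are connected. Therefore $\ker u\subseteq\mathcal C^0(\mathbf Z)$, where $\mathcal C^0$ is the identity component of the Néron model of $C_1$.

Suppose that $p\mid c$. For every type of reduction, $\mathcal C^0(\mathbf F_p)[p]$ has order at most $p$. Some non-zero rational point $Q\in C_1[p]$ therefore reduces to zero, and lies in the formal group over $\mathbf Z_p$. But $C_1\to C_1/\langle Q\rangle$ is étale by (7.2), and so is injective on the formal group. This contradiction shows that $c=1$. ∎

**Remark.** Of the infinitely many complex elliptic curves isogenous to $X_0(11)$, only $X_1(11)$ embeds in some $J_1(N)$.

Indeed, for $\ell\ne5$ the mod $\ell$ representation is surjective [22, §5.5], so the squares in $G$ fix no line. The three curves of conductor 11 form a chain of 5-isogenies. The 5-torsion is $\mathbf Z/5\oplus\mu_5$ in the middle and is non-split at the ends. In each case the squares fix only the lines fixed by $G$. Hence only these three curves satisfy (b′). They are semistable, and by (7.2) two of them have $X_1(11)$ as an étale cover.
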